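# Counting reduced words and counting graphs with given degrees are #P-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that counting the reduced words of a permutation is #P-complete, already for 4321-avoiding permutations. This proves a conjecture of Dittmer and Pak and answers a question of Monical, Pankow and Yong. On the way we prove that counting simple graphs with a given degree sequence is #P-complete. The reduction to reduced words uses domino cancellation, with blocks of prime length in place of dominoes.

## 1. Introduction

Let $\operatorname{red}(w)$ be the number of reduced words of a permutation $w$, that is, the number of shortest ways to sort $w$ by adjacent transpositions. Permutations are given in one-line notation. All reductions are polynomial-time Turing reductions.

### Previous results

Stanley [20] and Edelman and Greene [8] expressed $\operatorname{red}(w)$ as $\sum_\lambda a_{w\lambda}f^\lambda$, where $a_{w\lambda}\in\mathbb N$ and $f^\lambda$ counts standard Young tableaux. The number $\operatorname{red}(w)$ is computable in polynomial time when $w$ avoids 2143 [20] or 321 [2]. Samuel [18] proved #P-completeness when an arbitrary Coxeter group is part of the input. For symmetric groups, #P-completeness was conjectured by Dittmer and Pak [6, §8.5] (see also [15]), and the question was posed by Monical, Pankow and Yong [13].

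Counting nonnegative integer matrices with given margins, and computing Kostka and Littlewood–Richardson numbers, are #P-complete for binary input [7, 14]. Panova [16] recently proved this for unary input. See also [19] on #P-hardness in Schubert calculus. Hardness of the coefficients $a_{w\lambda}$ does not imply hardness of $\operatorname{red}(w)$. For 321-avoiding $w$ they are arbitrary Littlewood–Richardson numbers, yet $\operatorname{red}(w)$ is given by a determinant.

The number $B(r,c)$ of 0/1 matrices with row sums $r$ and column sums $c$ can be approximated in randomized polynomial time [10]. It can be computed exactly in polynomial time when the column sums are bounded [12].

### Results

**Theorem 1.** Computing $\operatorname{red}(w)$ is #P-complete, even for 4321-avoiding permutations $w$.

By [2], the pattern 4321 cannot be replaced by 321 unless FP = #P. The first half of the proof is of independent interest.

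**Theorem 2.** Computing $B(r,c)$ is #P-complete. So is counting labelled simple graphs with a given degree sequence.

**Corollary 3.** Computing the number $\mathfrak S_w(1,\dots,1)$ of reduced pipe dreams of $w$ is #P-complete, even for 4321-avoiding $w$.

Counting linear extensions is #P-complete for general posets [4], and for posets of height two or dimension two [6]. Our method also handles interval orders, for which we know of no earlier proof.

**Theorem 4.** Counting the linear extensions of an interval order is #P-complete.

The only hardness result we use is Valiant's theorem that counting perfect matchings of bipartite graphs is #P-complete [22]. We know [16] only through its citation in [19], so we have not been able to compare its proof with that of Theorem 2.

### Method

Brenti and Sentinelli [3, Proposition 3.6 and Theorem 3.8] group symbols into pairs and cancel terms by swapping inside a pair. Only "domino permutations" survive, and a signed count on $2m$ letters collapses to a count on $m$ letters.

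We use blocks of prime length $p$, rotate inside blocks, and count modulo $p$. In Section 4 we write $\operatorname{red}(w)$ as an exponentially long signed sum of numbers of words. In Section 5 we choose $w$ so that exactly one term survives the cancellation, and its coefficient is $\pm B(r,c)$.

## 2. Tools

For $k\in\mathbb Z^N$ write $|k|=\sum k_j$. Let $W(k)$ be the number of words having $k_j$ letters equal to $j$ for each $j$. Thus $W(k)=|k|!/\prod k_j!$ if all $k_j\ge0$, and $W(k)=0$ otherwise. The following is a case of Lucas's congruence.

**Lemma 5 (block cancellation).** Let $p$ be a prime dividing $|k|$. If $p$ divides every $k_j$, then $W(k)\equiv W(k/p)\pmod p$. Otherwise $W(k)\equiv0\pmod p$.

*Proof.* We may assume all $k_j\ge0$. Cut each word into $L=|k|/p$ consecutive blocks of length $p$. The group $(\mathbb Z/p)^L$ acts by rotating each block, and every nontrivial orbit has size divisible by $p$. The fixed words are those whose blocks are constant. Contract each such block to one letter. ∎

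We also use the identity
$$\sum_{b\in\mathbb F_p^*}b^j=\begin{cases}-1&\text{if }(p-1)\mid j,\\0&\text{otherwise.}\end{cases}\tag{1}$$

As in [4], it suffices to compute residues. Suppose an integer $0\le X<2^b$ can be computed modulo every prime $p>p_0$, in time polynomial in $p$ and the input size. Suppose also that $b$ and $p_0$ are polynomially bounded. By Chebyshev's estimates, the first $b$ primes above $p_0$ are polynomially bounded. The Chinese remainder theorem then recovers $X$ in polynomial time.

## 3. Proof of Theorem 2

Both problems are clearly in #P. Let $\Gamma$ be a graph on $\{1,\dots,n\}$, where $n=2s$, with at least one edge. We compute its number $\operatorname{pm}(\Gamma)$ of perfect matchings using an oracle for $B$. Put
$$Q=2n^3+n,\qquad K_i=Q+2ni^2+i\quad(1\le i\le n),\qquad D=\sum_iK_i .$$
Then $Q<K_i\le2Q$. For $i\ne j$ we have $i+j<2n$. So $K_i+K_j$ determines $i+j$ and $i^2+j^2$, and hence determines $\{i,j\}$. Encode the edges by the set
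$$E=\{K_i+K_j-1: ij\text{ is an edge of }\Gamma\}.$$
Its elements lie strictly between $2Q$ and $4Q$. Fix a prime $p>2nQ+1$, so that $D\le p-2$ and $4Q\le p-2$.

### Step 1: a point that encodes the graph

For $b\in\mathbb F_p^*$ choose $\mu_b\in\{0,\dots,p-1\}$ with $\mu_b\equiv-\sum_{k\in E}b^{-k}$. Let $a=(a_1,\dots,a_m)$ list each $b$ exactly $\mu_b$ times, so $m\le p^2$. By (1), for $1\le j\le p-2$,
$$\sum_h a_h^j=\begin{cases}1&\text{if }j\in E,\\0&\text{otherwise.}\end{cases}\tag{2}$$
In particular $m\ge1$.

Let $e_j$ be the elementary symmetric polynomials in $x_1,\dots,x_m$, and let $\partial_h=\partial/\partial x_h$. Newton's identities and (2) give $e_j(a)=0$ for $1\le j\le2Q$. Since $\partial_he_K=\sum_{i=0}^{K-1}(-x_h)^ie_{K-1-i}$, we obtain
$$e_{K_i}(a)=0,\qquad \partial_he_{K_i}(a)=(-a_h)^{K_i-1}.$$
Define $\langle f,g\rangle=\sum_h a_h\,\partial_hf(a)\,\partial_hg(a)\in\mathbb F_p$. By (2), for $i\neq j$,
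$$\langle e_{K_i},e_{K_j}\rangle=\begin{cases}(-1)^{K_i+K_j}&\text{if }ij\text{ is an edge of }\Gamma,\\0&\text{otherwise.}\end{cases}\tag{3}$$

### Step 2: a polynomial that the oracle evaluates

Define a linear operator $U$ on $\mathbb Z[x_1,\dots,x_m]$ by
$$U(x^k)=\prod_h x_h(x_h-1)\cdots(x_h-k_h+1).$$
Write $G=e_{K_1}\cdots e_{K_n}=\sum_kG_kx^k$. Let $r\in\mathbb N^m$ satisfy $\nu:=|r|-D\ge0$, and let $c=(K_1,\dots,K_n,1,\dots,1)$ with $\nu$ ones. Then
$$B(r,c)=[x^r]\,G\,e_1^{\nu}=\sum_kG_k\,W(r-k)=\frac{\nu!}{\prod_h r_h!}\,(UG)(r).\tag{4}$$
So one oracle call gives the exact integer $(UG)(r)$.

### Step 3: only pairings survive

Write $U=\sum_{j\ge0}U_j$, where $U_j$ lowers degree by exactly $j$.

**Lemma 6.** Let $g_1,\dots,g_{2s}$ be integer polynomials that vanish at $a$ modulo $p$. Then, in $\mathbb F_p$,
$$\big(U_s(g_1\cdots g_{2s})\big)(a)=(-1)^s\sum_{\mathcal M}\ \prod_{\{i,j\}\in\mathcal M}\langle g_i,g_j\rangle,$$
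where $\mathcal M$ runs over the partitions of $\{1,\dots,2s\}$ into pairs.

*Proof.* Over $\mathbb Q$, as formal power series in $z$,
$$U(e^{x\cdot z})=\prod_h(1+z_h)^{x_h}=\exp\Big(\sum_hx_h\big(-\tfrac{z_h^2}{2}+\tfrac{z_h^3}{3}-\cdots\big)\Big)\,e^{x\cdot z}.$$
Hence $U$ is obtained from the first factor on the right by replacing each monomial $x^\alpha z^\beta$ with the operator $x^\alpha\partial^\beta$.

Every monomial that occurs has $|\beta|\ge2|\alpha|$. Those belonging to $U_s$ have $|\beta|-|\alpha|=s$, so they satisfy $|\alpha|\le s$ and $|\beta|\le2s$. Therefore
$$U_s=\frac{(-1)^s}{2^ss!}\sum_{h_1,\dots,h_s}x_{h_1}\cdots x_{h_s}\,\partial_{h_1}^2\cdots\partial_{h_s}^2+(\text{terms of order less than }2s).$$
All denominators are products of integers at most $s+1<p$, so we may reduce modulo $p$.

Apply the Leibniz rule and evaluate at $a$. A term vanishes unless every $g_i$ is differentiated. So only the part of order $2s$ contributes, and each $g_i$ receives exactly one derivative. Each pairing $\mathcal M$ arises from $2^ss!$ assignments of derivatives to factors. ∎

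Lemma 6 and (3) give $(U_sG)(a)=(-1)^{s+D}\operatorname{pm}(\Gamma)$ in $\mathbb F_p$.

### Step 4: extraction

The polynomial $U_jG$ is homogeneous of degree $D-j$, where $0\le j\le D\le p-2$. By (1),
$$\sum_{\tau\in\mathbb F_p^*}\tau^{s-D}(UG)(\tau a)=-(U_sG)(a)=(-1)^{s+D+1}\operatorname{pm}(\Gamma).$$
For each $\tau$, lift $\tau a$ to an integer vector $r$ with entries between $p$ and $2p$. Then $D<|r|\le2p^3$. Formula (4) gives the integer $(UG)(r)$, which reduces to $(UG)(\tau a)$ modulo $p$.

Thus $p-1$ oracle calls of polynomial size determine $\operatorname{pm}(\Gamma)$ modulo $p$. Since $\operatorname{pm}(\Gamma)<2^{n^2}$, computing $B$ is #P-hard.

### Step 5: simple graphs

Given margins $r,c$ with $m$ rows and $|r|=|c|$, prescribe the degrees $r_i+m-1$ on a set $X$ of $m$ vertices, and the degrees $c_j$ on a disjoint set $Y$. In any realization, subtracting the two degree sums gives
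$$2\,\#\{\text{edges inside }X\}-2\,\#\{\text{edges inside }Y\}=m(m-1).$$
So $X$ is a clique and $Y$ is independent. The number of realizations is therefore $B(r,c)$. This proves Theorem 2. ∎

## 4. Overtaking particles

A *state* is a pair $(x,\pi)$, where $x_1<\dots<x_N$ are integers and $\pi\in S_N$. The particle at site $x_i$ has label $\pi(i)$. Let $\varepsilon_i$ be the $i$th unit vector and let $s_i=(i,i+1)$. There are two kinds of moves:

- a *step* $x\mapsto x+\varepsilon_i$, allowed if site $x_i+1$ is empty;
- a *swap* $\pi\mapsto\pi s_i$, allowed if $x_{i+1}=x_i+1$ and $\pi(i)>\pi(i+1)$.

Fix $t_1<\dots<t_N$. Let $R(x,\pi)$ count the sequences of moves from $(x,\pi)$ to $(t,\mathrm{id})$. Every move lowers
$$\ell(x,\pi)=|t|-|x|+\operatorname{inv}(\pi)$$
by one, so all these sequences have length $\ell(x,\pi)$.

We compute $R$ by a Bethe ansatz, a method familiar from exclusion processes [17, 21]. We need four standard properties of the double Schubert polynomials $\mathfrak S_\pi(u;v)\in\mathbb Z[u,v]$; see [11, Chapter VI].

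- **(S1)** $\mathfrak S_\pi$ is homogeneous of degree $\operatorname{inv}(\pi)$, and $\mathfrak S_{\mathrm{id}}=1$.
- **(S2)** Let $s_i$ exchange $u_i$ and $u_{i+1}$. Then $(\mathfrak S_\pi-s_i\mathfrak S_\pi)/(u_i-u_{i+1})$ equals $\mathfrak S_{\pi s_i}$ if $\pi(i)>\pi(i+1)$, and equals $0$ otherwise.
- **(S3)** $\mathfrak S_\pi(u;u)=0$ for $\pi\ne\mathrm{id}$.
- **(S4)** If $\pi=(n+1,\dots,n+m,1,\dots,n)$, then $\mathfrak S_\pi=\prod_{i\le m,\,j\le n}(u_i-v_j)$.

Put $A_{\pi,\sigma}=\mathfrak S_\pi(u_{\sigma(1)},\dots,u_{\sigma(N)};u_1,\dots,u_N)$. By (S2),
$$A_{\pi,\sigma}-A_{\pi,\sigma s_i}=\begin{cases}(u_{\sigma(i)}-u_{\sigma(i+1)})\,A_{\pi s_i,\sigma}&\text{if }\pi(i)>\pi(i+1),\\0&\text{otherwise.}\end{cases}\tag{5}$$

**Lemma 7.** The degree of $A_{\pi,\sigma}$ in $u_j$ is at most the number of inversions of $\sigma$ involving the value $j$. In particular it is at most $N-1$.

*Proof.* Induct on $\operatorname{inv}(\sigma)$, for all $\pi$ at once. By (S1) and (S3), $A_{\pi,\mathrm{id}}$ is constant. If $\sigma(i)<\sigma(i+1)$, passing to $\sigma s_i$ adds one inversion, between the values $\sigma(i)$ and $\sigma(i+1)$. By (5), only the degree bounds for these two variables need to increase, each by one. ∎

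For any $x\in\mathbb Z^N$ define
$$\Psi(x,\pi)=\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,A_{\pi,\sigma}\prod_{i=1}^Nu_{\sigma(i)}^{\,t_{\sigma(i)}-x_i}.$$
This Laurent polynomial is homogeneous of degree $\ell(x,\pi)$. Extend $W$ linearly to Laurent polynomials by setting $W(u^k)=W(k)$.

**Proposition 8.** For every state, $R(x,\pi)=W(\Psi(x,\pi))$.

*Proof.* Both sides vanish if $\ell=\ell(x,\pi)<0$. We induct on $\ell\ge0$.

*The case $\ell=0$.* Here $W(\Psi)$ is the constant term of $\Psi$. Suppose $\sigma$ contributes to it. Then $A_{\pi,\sigma}$ has a monomial $u^d$ with $x_i=t_{\sigma(i)}+d_{\sigma(i)}$ for all $i$.

Suppose $\sigma\ne\mathrm{id}$. Let $j$ be least with $\sigma(j)\ne j$, and let $k=\sigma^{-1}(j)$. Then $k>j$ and $\sigma(j)>j$, and exactly $k-j$ inversions involve the value $j$. Lemma 7 gives $x_k\le t_j+k-j$. On the other hand,
$$x_k\ge x_j+k-j\ge t_{\sigma(j)}+k-j>t_j+k-j.$$
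This is a contradiction, so only $\sigma=\mathrm{id}$ can contribute. By (S1) and (S3), the constant term is $1$ if $(x,\pi)=(t,\mathrm{id})$, and $0$ otherwise. This agrees with $R$.

*The case $\ell>0$.* Classifying words by their last letter gives $W(f)=W\big(f\sum_ju_j^{-1}\big)$ for every homogeneous $f$ of positive degree. Hence
$$W(\Psi(x,\pi))=\sum_{i=1}^NW(\Psi(x+\varepsilon_i,\pi)).\tag{6}$$
If site $x_i+1$ is empty, the $i$th term corresponds to a step.

Otherwise $x_{i+1}=x_i+1$. Group the permutations into pairs $\{\sigma,\sigma s_i\}$. Entries $i$ and $i+1$ of $x+\varepsilon_i$ are equal, so the two members of a pair carry the same monomial $M$ in $\Psi(x+\varepsilon_i,\pi)$. The pair contributes
$$\operatorname{sgn}(\sigma)\,M\,(A_{\pi,\sigma}-A_{\pi,\sigma s_i}).$$
If $\pi(i)<\pi(i+1)$, this is zero by (5).

If $\pi(i)>\pi(i+1)$, then (5) applied to $\pi s_i$ gives $A_{\pi s_i,\sigma}=A_{\pi s_i,\sigma s_i}$. By (5) applied to $\pi$, the contribution equals
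$$\operatorname{sgn}(\sigma)\big(Mu_{\sigma(i)}A_{\pi s_i,\sigma}-Mu_{\sigma(i+1)}A_{\pi s_i,\sigma s_i}\big).$$
This is the contribution of the same pair to $\Psi(x,\pi s_i)$. Thus $\Psi(x+\varepsilon_i,\pi)=\Psi(x,\pi s_i)$.

So the right side of (6) is the sum of $W(\Psi)$ over all states reached in one move. The function $R$ satisfies the same recurrence, which completes the induction. ∎

## 5. Proofs of Theorem 1 and Corollary 3

Reduced words have at most quadratic length, so $\operatorname{red}$ is in #P. For hardness we reduce from computing $B(r,c)$.

Let there be $m\ge1$ rows and $n\ge1$ columns. We may assume $|r|=|c|$, $0\le r_i\le n$ and $0\le c_j\le m$, since otherwise $B(r,c)=0$. Put
$$N=m+n,\qquad \pi=(n+1,\dots,N,1,\dots,n),\qquad d=(c_1,\dots,c_n,\,n-r_1,\dots,n-r_m).$$
Then $0\le d_j\le N-1$ and $|d|=mn=\operatorname{inv}(\pi)$. By (S4),
$$A_{\pi,\pi}=\prod_{i\le m,\ j\le n}(u_{n+i}-u_j).$$
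Expand this product, recording a $1$ in cell $(i,j)$ when $-u_j$ is chosen and a $0$ otherwise. This gives
$$[u^d]A_{\pi,\pi}=(-1)^{|c|}B(r,c).\tag{7}$$

Fix a prime $p>N^2$ and set
$$x_i=Ni,\qquad t_j=pj+N\pi^{-1}(j)-d_j,\qquad L=1+2+\dots+N.$$
We have $pj<t_j<p(j+1)$, so $t$ is increasing. Also $\ell(x,\pi)=pL$ and $L<p$.

### One term survives

**Lemma 9.** We have
$$R(x,\pi)\equiv(-1)^{mn+|c|}\,\frac{L!}{1!\,2!\cdots N!}\,B(r,c)\pmod p .$$

*Proof.* A monomial $u^{d'}$ of $A_{\pi,\sigma}$ gives the monomial $u^k$ in $\Psi(x,\pi)$, where $|k|=pL$ and
$$k_j=pj+N\big(\pi^{-1}(j)-\sigma^{-1}(j)\big)+(d'_j-d_j).$$
By Lemma 5, it contributes to $W(\Psi)$ modulo $p$ only if $p$ divides every $k_j$.

Lemma 7 gives $|d'_j-d_j|\le N-1$, so $|k_j-pj|\le N^2-1<p$. Divisibility therefore forces $k_j=pj$. Then $N$ divides $d'_j-d_j$, so $d'_j=d_j$ and $\sigma^{-1}(j)=\pi^{-1}(j)$.

Only the term with $\sigma=\pi$ and $d'=d$ remains. For this term, Lemma 5 gives $W(k)\equiv W(1,2,\dots,N)$. Now use Proposition 8, equation (7), and $\operatorname{sgn}(\pi)=(-1)^{mn}$. ∎

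Since $L<p$, the factor multiplying $B(r,c)$ is invertible modulo $p$.

*Example.* Take $r=c=(1)$ and $p=5$. Then $x=(2,4)$, $t=(8,12)$ and $\Psi=u_1^5u_2^{10}-u_1^4u_2^{11}$. So $R=3003-1365\equiv3\pmod5$, as the lemma predicts.

### The permutation

Let $T=t_N$, so $N^2<T<p(N+1)$. Define $w\in S_T$ by setting $w(x_i)=t_{\pi(i)}$ and placing the remaining values in the remaining positions in increasing order. Call the value $t_j$ the *particle* with label $j$, and call the other values *holes*.

The holes, the first $m$ particles and the last $n$ particles form three increasing subsequences of $w$. Hence $w$ avoids 4321.

**Lemma 10.** $\operatorname{red}(w)=R(x,\pi)$.

*Proof.* Reduced words correspond to *sorting sequences*, which turn $w$ into the identity by exchanging an adjacent decreasing pair at each stage.

Fewer than $N^2$ holes stand to the left of any particle in $w$, while $t_j-j\ge p>N^2$ holes are smaller than $t_j$. The holes are in increasing order, so every hole to the left of a particle is smaller than that particle. Thus the larger entry of every inversion of $w$ is a particle.

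Sorting only removes inversions, so this property persists. Every exchange in a sorting sequence is therefore a step or a swap. So every sorting sequence is a sequence of moves from $(x,\pi)$ to $(t,\mathrm{id})$. In particular $\operatorname{inv}(w)=\ell(x,\pi)$.

Conversely, take any sequence of moves from $(x,\pi)$ to $(t,\mathrm{id})$. It stays within the sites $1,\dots,T$, because no coordinate $x_i$ ever decreases. It keeps the holes in order. So it turns $w$ into the identity by $\ell(x,\pi)=\operatorname{inv}(w)$ adjacent exchanges, and it is a sorting sequence. ∎

The permutation $w$ can be written down in time polynomial in $p$. By Lemmas 9 and 10, $\operatorname{red}(w)$ determines $B(r,c)$ modulo $p$. Since $B(r,c)\le2^{mn}$, polynomially many primes determine $B(r,c)$. Theorem 1 now follows from Theorem 2. ∎

### Proof of Corollary 3

The pipe dream formula [2] puts the problem in #P. Let $\ell=\operatorname{inv}(w)$. Macdonald's identity [11, (6.11)] states that
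$$\ell!\,\mathfrak S_w(1,\dots,1)=\sum i_1i_2\cdots i_\ell,$$
where the sum runs over the reduced words $(i_1,\dots,i_\ell)$ of $w$.

Let $1^k\times w=(1,\dots,k,\,k+w(1),\,k+w(2),\dots)$. This permutation avoids 4321 whenever $w$ does. As in [9], the identity gives
$$\ell!\,\mathfrak S_{1^k\times w}(1,\dots,1)=\sum(i_1+k)\cdots(i_\ell+k).$$
The right side is a polynomial in $k$ of degree $\ell$ with leading coefficient $\operatorname{red}(w)$. Interpolation at $k=0,\dots,\ell$ recovers this coefficient. ∎

## 6. Proof of Theorem 4

An *interval order* is a finite family of real intervals, with $I<J$ when $I$ lies entirely to the left of $J$. Counting its linear extensions is clearly in #P.

Let $H$ be a bipartite graph with sides $\{1,\dots,n\}$ and $\{n+1,\dots,2n\}$, with $q$ edges and no isolated vertices. Put $d_v=\deg(v)-1$ for $v\le n$, and $d_v=1$ for $v>n$. Consider the graph polynomial (compare [1])
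$$f(z)=\prod_{ij\in H,\ i<j}(z_j-z_i).$$
A term of its expansion has exponent $d$ exactly when the edges choosing $z_j$ form a perfect matching. Hence $[z^d]f=(-1)^{q-n}\operatorname{pm}(H)$.

Fix a prime $p>n$. Add a vertex $0$ and join it to each $v$ by $p-1-d_v$ parallel edges. Since $|d|=q$, there are now $2n(p-1)$ edges. Let $P$ be the interval order consisting of the points $0,1,\dots,2n$ and one interval $[i+\frac13,\,j-\frac13]$ for each edge $ij$ with $i<j$.

A linear extension of $P$ places each such interval in a gap between consecutive points $g-1$ and $g$, where $i<g\le j$. It then orders the contents of each gap arbitrarily. So the number of linear extensions is
$$e(P)=\sum_k\big([y^k]F\big)\prod_{g=1}^{2n}k_g!,\qquad\text{where }F(y)=\prod_{\text{edges }ij}(y_{i+1}+\dots+y_j).$$
Placements with at least $p$ intervals in one gap cancel modulo $p$, by rotating a block of $p$ of them. Since $\deg F=2n(p-1)$, only $k=(p-1,\dots,p-1)$ survives. By Wilson's theorem,
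$$e(P)\equiv[(y_1\cdots y_{2n})^{p-1}]F\pmod p.$$

By (1), this coefficient equals $\sum_{y\in\mathbb F_p^{2n}}F(y)$, as in the usual proof of the Chevalley–Warning theorem [5]. It is therefore unchanged by the invertible substitution $z_j=y_1+\dots+y_j$. In the new variables, $F=f(z)\prod_vz_v^{\,p-1-d_v}$. Hence
$$e(P)\equiv[z^d]f=(-1)^{q-n}\operatorname{pm}(H)\pmod p.$$
The poset $P$ has $2np+1$ elements, so the Chinese remainder theorem completes the reduction. ∎

## References

1. N. Alon, M. Tarsi, Colorings and orientations of graphs, *Combinatorica* 12 (1992).
2. S. Billey, W. Jockusch, R. Stanley, Some combinatorial properties of Schubert polynomials, *J. Algebraic Combin.* 2 (1993).
3. F. Brenti, P. Sentinelli, Odd and even major indices and one-dimensional characters for classical Weyl groups, arXiv preprint, 2020.
4. G. Brightwell, P. Winkler, Counting linear extensions, *Order* 8 (1991).
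5. C. Chevalley, Démonstration d'une hypothèse de M. Artin; E. Warning, Bemerkung zur vorstehenden Arbeit von Herrn Chevalley, *Abh. Math. Sem. Univ. Hamburg* 11 (1935).
6. S. Dittmer, I. Pak, Counting linear extensions of restricted posets, arXiv:1802.06312.
7. M. Dyer, R. Kannan, J. Mount, Sampling contingency tables, *Random Structures Algorithms* 10 (1997).
8. P. Edelman, C. Greene, Balanced tableaux, *Adv. Math.* 63 (1987).
9. S. Fomin, A. N. Kirillov, Reduced words and plane partitions, *J. Algebraic Combin.* 6 (1997).
10. M. Jerrum, A. Sinclair, E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, *J. ACM* 51 (2004).
11. I. G. Macdonald, *Notes on Schubert Polynomials*, LACIM, 1991.
12. J. Miller, M. Harrison, Exact enumeration and sampling of matrices with specified margins, arXiv:1104.0323.
13. C. Monical, B. Pankow, A. Yong, Reduced word enumeration, complexity, and randomization, arXiv:1901.03247.
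14. H. Narayanan, On the complexity of computing Kostka numbers and Littlewood–Richardson coefficients, *J. Algebraic Combin.* 24 (2006).
15. I. Pak, What is a combinatorial interpretation?, arXiv:2209.06142.
16. G. Panova, Counting contingency tables, Kostka numbers, and Littlewood–Richardson coefficients with unary inputs is #P-complete, preprint, 2026 (as cited in [19]).
17. G. Schütz, Exact solution of the master equation for the asymmetric exclusion process, *J. Stat. Phys.* 88 (1997).
18. M. Samuel, Word posets, with applications to Coxeter groups, arXiv:1108.3638.
19. *A Schubert Sandwich: #P-Hardness and Conditional Completeness*, arXiv:2612.11453.
20. R. Stanley, On the number of reduced decompositions of elements of Coxeter groups, *European J. Combin.* 5 (1984).
21. C. Tracy, H. Widom, On the asymmetric simple exclusion process with multiple species, *J. Stat. Phys.* 150 (2013).
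22. L. Valiant, The complexity of computing the permanent, *Theoret. Comput. Sci.* 8 (1979).
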